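\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\rA}{\mathrm A}
\newcommand{\rD}{\mathrm D}
\newcommand{\rE}{\mathrm E}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cha}{\operatorname{char}\Bbbk}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Del Pezzo surfaces of rank one and height at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Palka and Pe{\l}ka have classified the del Pezzo surfaces of Picard rank one which have height at most $3$ or a descendant with elliptic boundary. We classify all the others, up to isomorphism and in every characteristic. Outside characteristics $2$, $3$, $5$ their singularity types form two infinite series and eight sporadic cases. Characteristic $2$ adds two series and one type, characteristic $3$ adds $25$ types, and characteristic $5$ adds three.
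\end{abstract}
\maketitle

\section{Introduction}

We work over an algebraically closed field $\Bbbk$. By a \emph{del Pezzo surface} we mean a normal projective surface $\bar X$ with $-K_{\bar X}$ ample, and \emph{rank} means Picard rank. Let $\pi\colon X\to\bar X$ be the minimal resolution, with reduced exceptional divisor $D$. The \emph{height} $\hgt(\bar X)$ is the least value of $F\cdot D$, where $F$ is a fiber of a $\P^1$-fibration of $X$. One says that $\bar X$ has a \emph{descendant with elliptic boundary} if some birational morphism from $X$ to a normal surface pushes $D$ forward to an irreducible curve of arithmetic genus one which avoids the singular points.

Both notions are due to Palka and Pe{\l}ka. In rank one they classified the surfaces of height at most $2$ \cite[Theorem A]{PP24}, those having a descendant with elliptic boundary \cite[Theorem E]{PP24}, and those of height $3$ \cite{PP25}. We treat everything that remains, so the classification now has no restriction on the height.

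\subsection{Main result}
Singularity types are written as in \cite{PP24}. Thus $[a_1,\dots,a_n]$ is a chain, $\langle b;T_1,T_2,T_3\rangle$ is a fork, and $(2)_k$ is the entry $2$ repeated $k$ times.

\begin{theoremA}\label{thm}
Let $\bar X$ be a singular del Pezzo surface of rank one. The following conditions are equivalent.
\begin{enumerate}
\item $\hgt(\bar X)\geq4$, and $\bar X$ has no descendant with elliptic boundary.
\item $\bar X$ is one of the surfaces of Table \ref{t1}, which are constructed in Examples \ref{ex1}--\ref{ex3}.
\end{enumerate}
The table gives the characteristics in which each type occurs and the number of isomorphism classes of such surfaces. Those in row \textup{19} have height $6$, and all the others have height $4$.
\end{theoremA}

\begin{table}[ht]\small
\begin{tabular}{r|l|l|c|c}
&singularity type&$Y;\ \delta;\ (s,t);$ cluster over $p$&$\cha$&number\\\hline
1&$[2,3,(2)_6]+[3,2]$&$\rA_1;6;(1,1);N_2$&any&$2$ ($1$ in char.\ $3$)\\
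2&$[2,2,3,2,2,2]+[3,2]+\rA_2$&$\rA_1+\rA_2;3;(1,1);N_3$&$\ne3$&$2$\\
3&$[2,3,(2)_4]+[3,2,2]+\rA_1$&$\rA_1+\rA_2;4;(1,1);N_2$&$\ne2$&$2$\\
4&$[3,(2)_5]+[2,3,2,2]$&$\rA_1+\rA_2;5;(1,1);N_1$&any&$2$ ($1$ in char.\ $5$)\\
5&$[2,3,2,2,2]+[3,(2)_4]$&$\rA_4;3;(1,1);N_2$&any&$2$ ($1$ in char.\ $3$)\\
6&$[2,3,2,2]+[2,3,2]+\rA_3$&$2\rA_1+\rA_3;2;(1,1);N_2$&$\ne2$&$1$\\
7&$[3,2,2]+[2,2,3,2,2]+\rA_2$&$3\rA_2;2;(1,1);N_1$&$\ne2,3$&$1$\\
8&$[2,2,4,2]+[2,2,3,2,2]+\rA_2$&$3\rA_2;1;(1,1);N_3$&$\ne3$&$1$\\
9&$[2,3,(2)_k]+[2,2,k+2,2,2]+\rA_2$&$3\rA_2;1;(1,k);N_2$&any&$1$\\
10&$[2,3,(2)_{k-1},3]+\langle k+2;[2],[2,2],[2,2]\rangle+\rA_2$&$3\rA_2;1;(2,2k-1);N_2$&any&$1$\\\hline
11&$[3,(2)_k]+\langle k+2;[2],[2],[2]\rangle+4\rA_1$&$7\rA_1;1;(1,k);N_1$&$2$&$\mathcal M^2$\\
12&$[3,(2)_k]+\langle k+2;[2],[2],[2]\rangle+\rD_4$&$3\rA_1+\rD_4;1;(1,k);N_1$&$2$&$\mathcal M^1$\\
13&$[\Gamma_i,k+1,2,2]+[2,3,(2)_{k-1}]+\Pi_i+\rA_2$&$\rA_1+\rA_2;3;(k,1);P_i$&$3$&$1$\\
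14&$[\Gamma_i^+,(2)_k]+[2,2,k+2,2,2]+\Pi_i+\rA_2$&$3\rA_2;1;(1,k);P_i$&$3$&$1$\\
15&$[4,(2)_6]+[3,2]+[3]+\rA_1$&$\rA_1;6;(1,1);P_0$&$3$&$1$\\
16&$[4,2,2,2]+[3,(2)_4]+[3]+\rA_1$&$\rA_4;3;(1,1);P_0$&$3$&$1$\\
17&$[5,2,2,2]+[3,(2)_4]+[3,2,2]$&$\rA_4;3;(1,1);P_1$&$3$&$1$\\\hline
18&$2[3]+[3,2]+\rE_6$&Example \ref{ex2}&$3$&$1$\\
19&$2[3]+[3,2]+3\rA_2$&Example \ref{ex2}&$3$&$\mathcal M^1$\\\hline
20&$[3,2,2]+2[3]+\rA_5$&Example \ref{ex3}&$2$&$1$\\
21&$[3]+2[3,2]+\rA_4+\rA_1$&Example \ref{ex3}&$5$&$1$\\
22&$[3,(2)_5]+[4,2]+[3,2]+\rA_1$&Example \ref{ex3}&$5$&$1$\\
23&$[3]+[4,2]+[2,3,2,2]+\rA_4$&Example \ref{ex3}&$5$&$1$
\end{tabular}\smallskip
\caption{Rows 1--17 refer to Example \ref{ex1}. In rows 9--12, $k\ge1$. In rows 13 and 14, either $k=1$ and $1\le i\le8$, or $k\in\{2,3\}$ and $i=1$. For $\Gamma_i,\Pi_i$ see Table \ref{t2}; $\Gamma_i^+$ is $\Gamma_i$ with its last entry raised by one. The symbol $\mathcal M^r$ means $r$ moduli.}\label{t1}
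\end{table}

Surfaces having a descendant with elliptic boundary are covered by \cite[Lemma 1.12(c)]{PP24}. So in rank one the theorem also gives the bound $\hgt\le4$ for $\cha\ne2,3$, which is Conjecture 1.2 there.

\subsection{Outline of the proof}
We do not start from a fibration realizing the height, but from one whose fiber has the smallest degree with respect to $-K_{\bar X}$. Such a fiber meets each connected component of $D$ at most twice (Lemma \ref{degree}). The fibration comes from a minimal model program, whose outcome leads to three cases (Lemma \ref{cases}). After giving the constructions in Section \ref{s3}, we settle these cases in Sections \ref{s4}--\ref{s6}. Heights are computed in Section \ref{s7}, and earlier work is discussed in Section \ref{s8}.

\section{Preliminaries}\label{s2}

\subsection{Known results and conventions}
We use the following facts about del Pezzo surfaces of rank one.
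\begin{itemize}
\item One which is not log terminal has height at most $3$ or a descendant with elliptic boundary \cite[Proposition B]{PP24}.
\item The singular canonical ones of degree $d\ge3$ have types $\rA_1$ ($d=8$), $\rA_1+\rA_2$ ($d=6$), $\rA_4$ ($d=5$), $2\rA_1+\rA_3$, $\rD_5$ ($d=4$), and $\rA_1+\rA_5$, $\rE_6$, $3\rA_2$ ($d=3$). The last has height $2$ and the others have height $1$. For $d=2$, only $7\rA_1$ and $3\rA_1+\rD_4$ have three points of type $\rA_1$. The only canonical types of height more than $2$ are $4\rA_2$ and $8\rA_1$. They have degree $1$, height $4$, and descendants with elliptic boundary. See \cite[Table 15]{PP24} and \cite{PPopen}.
\end{itemize}
In Sections \ref{s2} and \ref{s4}--\ref{s6} we assume condition (1) of Theorem \ref{thm}. So $\bar X$ is log terminal and not canonical, and exhibiting a fibration of height at most $3$ gives a contradiction. The surface $X$ is rational, $-K=-K_X$ is big, $D$ is a disjoint union of admissible chains and forks, and every negative curve outside $D$ is a $(-1)$-curve.

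Write $\pi^*K_{\bar X}=K+\sum\cf(T)T$. For a fiber $F$ and a $(-1)$-curve $A$ we have
\begin{equation}\label{cf}
\textstyle\sum\cf(T)\,T\cdot F<2,\qquad\sum\cf(T)\,T\cdot A<1 .
\end{equation}
Two components of $D$ are \emph{joined} if they lie in one connected component, and are \emph{neighbours} if they meet. A component $T$ is \emph{heavy} if $T^2\le-3$. A heavy curve is \emph{special} if its connected component is $[3,(2)_m]$ with $m\geq0$.

Coefficients can be estimated from below by computing them for a subgraph with smaller weights \cite[3.1.3]{Ale}. They can also be computed on a negative definite part of the image of $D$ on any blowdown of $X$. This follows from the negativity lemma, since the image of $-\pi^*K_{\bar X}$ is nef. All the numerical bounds for $\cf$ below are obtained in these two ways. For a $(-b)$-curve with $(-2)$-twigs of lengths $m_i$, the bound is $(b-2)/(b-\sum\frac{m_i}{m_i+1})$. A heavy curve with $k$ neighbours has $\cf\ge\frac2{6-k}$, and a non-special one has $\cf\ge\frac12$. So \eqref{cf} has the following consequences.
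\begin{itemize}
\item The heavy curves have total degree at most $5$ on $F$. If this degree is $4$, some horizontal one is special. If it is $5$, all the horizontal ones are special, except possibly one section.
\item A $(-1)$-curve meets heavy curves at most twice. If it does so twice within one connected component of $D$, then it meets one special curve twice.
\end{itemize}

The \emph{excess} of a degenerate fiber is the number of its $(-1)$-curves minus one; smooth fibers have excess $0$. By \cite[Lemma 2.8]{PP24},
\begin{equation}\label{excess}
\text{the excesses of all fibers add up to }\#D_{\rm hor}-1 .
\end{equation}
A degenerate fiber of excess $0$ has exactly two components of multiplicity one, and both lie in $D$. A \emph{vertical class} is a class $E$ with $E^2=K\cdot E=-1$ and $E\cdot F=0$. Then $F-E$ is another one, and every section meets $E$ zero times or once.

Let $L$ be a positive multiple of $-\pi^*K_{\bar X}$, and put $\eps=-K\cdot L>0$. For a birational morphism from $X$ to a smooth surface, the points blown up, including the infinitely near ones, are its \emph{centres}. A centre $j$ has a total exceptional divisor $E_j$, an exceptional curve $\hat E_j$, and a \emph{weight} $a_j=L\cdot E_j>0$. Since $L$ is trivial on $D$, the $L$-degree of the image of a component of $D$ is the sum of the weights of the centres on it, counted with multiplicities. In particular, $\hat E_j\subseteq D$ if and only if $\hat E_j$ carries a centre, and then $a_j$ is the total weight of the centres on it. The centres over one point form a \emph{cluster}. A cluster is \emph{simple} if it produces only one $(-1)$-curve, and then its centres are totally ordered.

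\subsection{Minimal fibrations}
Contract the $(-2)$-curves of $X$. On the resulting canonical surface run the $K$-minimal model program with scaling of $-\pi^*K_{\bar X}$, see \cite{Tan}. Each step contracts the image of a $(-1)$-curve. Together with the exceptional curves over the singular points on it, this curve is negative definite. So they form a chain $[1,2,\dots,2]$, which contracts to a smooth point, cf.\ \cite{Mor}.

We obtain $\phi\colon X\to Y$, where $Y$ is the minimal resolution of a Mori fiber space $\bar Y$. Let $R$ be the exceptional divisor of $Y\to\bar Y$. No centre lies on $R$. The components of $D$ which are neither contracted nor mapped into $R$ are called \emph{survivors}; they are heavy. We give a curve and its images the same name. Scaling $L$ by the last threshold of the program, we get
\begin{equation}\label{weights}
\textstyle K+L=\alpha F+\sum(1-a_j)E_j,\qquad 0<a_j\le1 .
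\end{equation}
Here $\alpha\ge0$ and $F$ is a fiber if $\bar Y$ is fibered over a curve, and the term $\alpha F$ is absent if $\rho(\bar Y)=1$. In the latter case put $d=K_Y^2$. Then $\sum a_j=d-\eps$, and comparing Picard ranks gives
\begin{equation}\label{count}
\#\{\text{survivors}\}=\#\{(-1)\text{-curves contracted by }\phi\}.
\end{equation}

If $\rho(\bar Y)=1$ and $Y\ne\P^2$, let $F$ come from a fibration realizing $\hgt(\bar Y)$. If $Y=\P^2$, let $F$ come from the lines through a proper centre $o$ of maximal weight. In all cases $F$ is \emph{minimal}: we have $L\cdot M\ge L\cdot F$ for every nef class $M$ with $-K\cdot M\ge2$. For $Y\neq\P^2$ this follows from \eqref{weights} and $L\cdot F=2$. For $Y=\P^2$, a class $M$ of degree $m$ has $\sum M\cdot E_j\le3m-2$, so $L\cdot M\ge3m-(3m-2)a_o\ge3-a_o$.

A nonzero nef class with $M\cdot F\le1$ has $-K\cdot M\ge2$, because it is a multiple of $F$ or has $p_a\le0$. Passing to moving parts, we get
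\begin{equation}\label{min}
h^0(M)\ge2\text{ and }M\cdot F\le1\quad\Longrightarrow\quad L\cdot M\ge L\cdot F .
\end{equation}

\begin{lemma}\label{degree}
Every connected subdivisor $G$ of $D$ satisfies $G\cdot F\le2$.
\end{lemma}
\begin{proof}
Each component of $D$ has degree at most $5$, so a minimal counterexample has $3\le G\cdot F\le5$. We have $L\cdot(K+G+F)<L\cdot F$, and $h^0(K+G+F)\ge G\cdot F-1$ by Riemann--Roch. So \eqref{min} gives $G\cdot F\ge4$. The moving part $M$ of this system has $h^0(M)\ge3$ and $M\cdot F\le3$, and $-K\cdot M=1$ by minimality. If $M^2=1$ then $M$ is the pullback of a line under a birational morphism to $\P^2$, so $-K\cdot M=3$, which is false. Hence $M^2\ge3$ and $h^0(K+M)\ge2$. Now $K+M$ contradicts \eqref{min}.
\end{proof}

A \emph{bisection} is a $2$-section in $D$, or a chain in $D$ whose two tips are sections. By Lemma \ref{degree}, a bisection is joined with no other horizontal curve. For a bisection $G$, let $X\to X_G$ contract vertical $(-1)$-curves disjoint from $G$ for as long as possible.

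\begin{lemma}\label{bis}
(a) On $X_G$ we have $K+G+F=0$. The centres of $X\to X_G$ have total weight $L\cdot F-\eps$.

(b) Any two sections $T_1,T_2\subseteq D-G$ become $(-1)$-curves on $X_G$, and they pass through a common centre.
\end{lemma}
\begin{proof}
On $X_G$ the divisor $K+G$ is nonnegative on vertical curves and trivial on $F$, so it is a multiple of $F$. Intersecting with $G$ gives (a), and $K\cdot T_i=-1$ follows. Suppose there is no common centre. Then on $X_G$ we have $T_1\cdot T_2\le1$ and $L\cdot(T_1+T_2)<L\cdot F$. If $T_1\cdot T_2=1$, this contradicts minimality. Otherwise choose a vertical class $E$ with $T_1\cdot E=1$ and $T_2\cdot E=0$, and add the inequalities \eqref{min} for $T_1+E$ and $T_2+F-E$.
\end{proof}

\begin{lemma}\label{cases}
If $\rho(\bar Y)=1$, then on $Y$ each survivor $T$ is either a singular member of $|-K_Y|$, or a smooth curve with $\delta_T:=-K_Y\cdot T<d$. Moreover, one of the following holds.
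\begin{itemize}
\item[(I)] $\rho(\bar Y)=1$, and some survivor is singular on $Y$.
\item[(II)] All horizontal components of $D$ are heavy.
\item[(III)] All horizontal components of $D$ are heavy, except one section $\Sigma$. If $D$ contains a $2$-section, then $Y=\P^2$ and all survivors are lines and conics.
\end{itemize}
\end{lemma}
\begin{proof}
A fibered $\bar Y$ gives (II), so let $\rho(\bar Y)=1$. If $T$ is smooth on $Y$, then $\delta_T\le\sum a_j<d$.

Let $T\cdot F=2$. By Lemma \ref{bis}(a), $K+T+F$ is the sum of the vertical classes disjoint from $T$, and at most one of them has $L$-degree at least $\frac12L\cdot F$. Every vertical class other than the $E_j$ has such a degree. If $T$ is double at a centre $j\neq o$, that one class is $F-E_j$, and pushing forward gives $K_Y+T=0$. For $Y=\P^2$ the same push-forward shows that $\deg T\le3$ in any case.

Let $T\cdot F\le1$. Then $T$ can be singular on $Y$ only if $Y=\P^2$ and $T$ has some degree $m\geq3$ and multiplicity $m-1$ at $o$. In that case $3m\le(m-2)a_o+\sum a_j<m+7$, so $m=3$. This proves the first assertion.

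Assume that (I) fails. If $Y=\P^2$, then $\hat E_o$ is the only possible horizontal $(-2)$-curve. If $\hgt(\bar Y)=1$, then every survivor has $T\cdot F\le2\delta_T/d<2$. In both cases we get (II) or (III).

In the remaining case $d\le3$. Survivors exist, so $d\ge2$ and $F\cdot R=2$. Two survivors meet on $Y$ at most $\delta_T\delta_{T'}/d$ times. So they are disjoint, unless $d=3$ and $\delta_T=\delta_{T'}=2$. In that case they share at most one centre, and $4\le1+\sum a_j<4$, which is absurd. Hence $\sum\delta_T\le\sum a_j<d$, and $F\cdot D\le3$, a contradiction.
\end{proof}

In cases (II) and (III) we rescale $L$ so that $L\cdot F=2$. In case (III), contracting the vertical curves which miss $\Sigma$ gives the \emph{$\F_2$-model} $X\to\F_2$. It pushes $L$ forward to $-K_{\F_2}$, and it satisfies \eqref{count} with $R=\Sigma$, although its vertical survivors need not be heavy. Applying \eqref{min} to $\Sigma+2F-E_i-E_j$ shows that its weights satisfy
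\begin{equation}\label{two}
a_i+a_j\le2\qquad(i\ne j).
\end{equation}

\section{Constructions}\label{s3}

\begin{example}[A totally tangent curve]\label{ex1}
Let $Y$ be the minimal resolution of a canonical del Pezzo surface of rank one and degree $d$, with exceptional divisor $R$. Let $C\in|-K_Y|$ be irreducible, with a double point $p$. Let $T$ be a smooth rational curve of degree $\delta=-K_Y\cdot T<d$ which meets $C$ in a single point $q\ne p$.

Blow up $\delta$ times at $q$ along $C$. Call the result $Z$, and the last exceptional curve $E$. Then blow up a simple cluster over $E\cap T$ and a simple cluster over $p$, with $(-1)$-curves $A_q$ and $A_p$. Let $D$ be the reduced preimage of $R+C+T$ with $A_p$ and $A_q$ removed. If $D$ consists of admissible chains and forks, contracting it gives a surface of rank one.

Let $s,t$ be the multiplicities of $A_q$ in the total transforms of $E,T$, and let $\kappa$ be its discrepancy over $Z$. Let $e$ be the multiplicity of $A_p$ in the total transform of $C$, and let $e-x$ be its discrepancy. Put $N=\delta s+t$. The class $L$ which is trivial on $D$ and pushes forward to $-K_Y$ has $L\cdot A_q=\delta/N$ and $e\,L\cdot A_p=d-\delta+\delta t/N$. Moreover $-K\cdot L=x\,L\cdot A_p-\kappa\,L\cdot A_q$. So the surface is del Pezzo if and only if
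\begin{equation}\label{dP}
\tfrac xe\,\bigl((d-\delta)N+\delta t\bigr)>\delta\kappa .
\end{equation}
We have $\kappa\ge s+t-1$, with equality exactly when all blowups over $E\cap T$ are \emph{inner}, that is, centred at nodes of the total transform of $E+T$. In Table \ref{t1} they are inner, so they are determined by $(s,t)$. Over $p$ we use the following clusters.
\begin{itemize}
\item $N_n$ consists of $n$ blowups along one branch of $C$, with $n\le2$ if $p$ is a cusp. Here $x/e=1/(n+1)$.
\item $P_0$ is the embedded resolution of a cusp, with exceptional curves $E_1,E_2,E_3$. Here $x/e=1/3$.
\item One may continue $P_0$ at a point of $E_3$. Let $s'$ be the multiplicity of $A_p$ in the total transform of $E_3$. Suppose the further blowups are inner, over $E_3\cap G$ with $G=C$, $E_1$ or $E_2$, and let $t'$ be the multiplicity for $G$. Then $x=s'+1$, and $e=6s'+t'$, $6s'+2t'$ or $6s'+3t'$, respectively. If they are not inner, then $x\le s'$ and $e\ge6s'$. The continuations with $x/e>1/5$ are the clusters $P_1,\dots,P_8$ of Table \ref{t2}.
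\end{itemize}

\begin{table}[ht]\small
\begin{tabular}{c|cccccccc}
$i$&1&2&3&4&5&6&7&8\\\hline
$G$&$C$&$C$&$C$&$C$&$C$&$E_1$&$E_1$&$E_2$\\
$(s',t')$&$(1,1)$&$(1,2)$&$(1,3)$&$(2,1)$&$(3,1)$&$(1,1)$&$(2,1)$&$(1,1)$\\
$x/e$&$2/7$&$1/4$&$2/9$&$3/13$&$4/19$&$1/4$&$3/14$&$2/9$\\
$\Gamma_i$&$[4]$&$[5]$&$[6]$&$[2,4]$&$[2,2,4]$&$[2,2,3]$&$[2,3,3]$&$[3,2,3]$\\
$\Pi_i$&$[3,2,2]$&$\langle2;[3],[2],[2]\rangle$&$\langle2;[3],[2],[2,2]\rangle$&$[3,3,2]$&$[3,4,2]$&$[4]$&$[4,2]$&$[3]$
\end{tabular}\smallskip
\caption{The clusters $P_i$ and their contributions to Table \ref{t1}.}\label{t2}
\end{table}

The data in rows 1--17 satisfy \eqref{dP} and give the stated types. In rows 6, 11 and 12 the curve $T$ meets $R$ only in components of type $\rA_1$. We now find all the triples $(Y,C,T)$ which occur.

\emph{Type $\rA_1+\rA_2$.} Here $C$ is a Weierstrass curve in $\P(1,2,3)$, and $C\setminus\{p\}$ is $\mathbb G_m$ or $\mathbb G_a$. The curve $T\in|\mathcal O(\delta)|$ is determined by $q$. It exists and is irreducible exactly when $q$ has order $\delta$. In the nodal case the automorphisms of $(Y,C)$ act by inversion, which also exchanges the branches at $p$. A branch has to be chosen when $n\ge2$, so we get two classes in each of rows 2--4. In the cuspidal case $\delta=\cha$, and dilations act transitively on the possible points $q$.

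\emph{Types $\rA_4$ and $\rA_1$.} The triples of type $\rA_4$ with $\delta=3$ arise from the previous ones by blowing up the origin of $C$. Then $Z$ has type $\rA_2+\rA_5$, and $E$ meets a tip of each chain. Contracting $E$ with the other chain gives a bijection with the triples of type $\rA_1$ and $\delta=6$.

\emph{Type $2\rA_1+\rA_3$.} This pair arises from type $\rA_1+\rA_2$ by two blowups along $C$ at a point of order $2$, and $q$ must have order $4$. So $C$ is nodal. Translation by the point of order $2$ extends to $Y$, exchanging the two degenerate fibers. Hence there is one class.

\emph{Type $3\rA_2$.} Here $Y$ resolves the cubic $\{uvw=z^3\}$, and $C=\{u+v+w=3z\}$ is cuspidal exactly when $\cha=3$. For $\delta=1$, $T$ is one of the three lines. For $\delta=2$, $T$ is the conic in the plane $u=4z$, up to a permutation of $u,v,w$, and $\cha\ne2,3$. A transposition fixing $T$ exchanges the branches of a node, so there is one class.

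\emph{Types $7\rA_1$ and $3\rA_1+\rD_4$.} Here $\cha=2$, and the pairs $(Y,C)$ have $2$ and $1$ moduli, respectively \cite[Table 15]{PP24}. The curve $T$ is one of finitely many $(-1)$-curves.

In rows 1--12 all weights are less than $1$. So $L$ is the smallest multiple of $-\pi^*K_{\bar X}$ for which $K+L$ is effective, and the support of $K+L=\sum(1-a_j)E_j$ recovers $X\to Y$. Non-isomorphic data therefore give non-isomorphic surfaces.
\end{example}

\begin{example}[Two cuspidal curves]\label{ex2}
Let $\cha=3$. Let $Y$ resolve one of the following cubics, with the indicated plane sections.
\begin{itemize}
\item Type $\rE_6$: $\{wz^2=v^2z-u^3\}$, with $T=\{w=0\}$ and $C=\{w=v\}$.
\item Type $3\rA_2$: $\{uvw=z^3\}$, with $T=\{u+v+w=0\}$ and $C=\{au+bv+cw=0\}\ne T$, where $a+b+c=0$ and $abc\ne0$.
\end{itemize}
Both $T$ and $C$ are cuspidal, and they meet only at the cusp of $T$. The pair $(Y,T)$ is unique \cite[Table 15]{PP24}, so up to isomorphism these are all such triples.

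Resolve the cusp of $T$, with exceptional curves $E_1,E_2,A$. Blow up the cusp of $C$ once, with exceptional curve $A'$. Contracting $D=R+T+E_1+(C+E_2)$ gives rows 18 and 19. These surfaces are del Pezzo, because a conic $F$ of $Y$ has $\sum\cf(T')\,T'\cdot F=\frac23+\frac45<2$. The surface $X$ determines $A$ and $A'$ up to finitely many choices, so row 19 has one modulus.
\end{example}

\begin{example}[A conic and a cubic]\label{ex3}
In $\P^2$ with affine coordinates $(x,y)$, take the conic $C=\{y^2-xy+1=0\}$. Let $q$ and $o$ be the points at infinity of the $x$-axis and of the $y$-axis. Blow up $o$, with exceptional curve $T_1$. Let $T_2$ be the cubic $(x^2-1)y=x$ if $\cha=2$, and $(x^2-x-1)y=x-1$ if $\cha=5$. It is tangent to $T_1$; separate them by two blowups.

If $\cha=2$, blow up six times at $q$ along $C$, and once at a point of $C\cap\{x=1\}$. If $\cha=5$, blow up five times at $q$ and twice at $(2,1)$, always along $C$. Let $D$ consist of $C,T_1,T_2$ and the $(-2)$-curves in the fibers of $x$. This gives rows 20 and 21. In characteristic $5$, one more blowup on $T_2$ over $q$ gives row 22, and one more blowup on $T_1$ over $T_1\cap T_2$ gives row 23.

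In each case $2\cf(C)+\cf(T_1)+\cf(T_2)<2$, so the surface is del Pezzo. Exchanging the roles of $T_1$ and $T_2$ replaces the parameter $y$ on $C$ by $1/y$; see the normal form in the proof of Proposition \ref{p5}. Hence the two choices in characteristic $2$ give the same surface.
\end{example}

\section{Anticanonical subdivisors}\label{s4}

We consider two situations together.
\begin{itemize}
\item[(i)] Case (I) holds, $G$ is a survivor with a double point $p\in Y$, and all other survivors miss $p$ and are disjoint from $G$ on $X$.
\item[(ii)] Case (III) holds, $G$ is a bisection not containing $\Sigma$, and $D-G-\Sigma$ contains a section. In this situation $X\to Y$ denotes the $\F_2$-model.
\end{itemize}
In both, $G$ maps to a member of $|-K_Y|$. In (ii) this member is irreducible with a double point $p$, or it consists of two sections which meet twice. They are joined at or over only one of these two points, and we call the other one $p$. (If one point is infinitely near to the other, $p$ is the proper one.)

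Thus $G\cdot E_p=2$. Every other centre $j$ has $G\cdot E_j=1$ or $0$, and we call it \emph{on} or \emph{off}, accordingly. Since $K+G=-E_p+\sum_{\rm off}E_j$, we have
\begin{equation}\label{off}
\textstyle O:=\sum_{\rm off}a_j=a_p-\eps<a_p .
\end{equation}
For a survivor $T\not\subseteq G$ put $m_j=T\cdot E_j$ and $o_T=\sum_{\rm off}m_ja_j$. The equality $L\cdot T=0$ gives
\begin{equation}\label{oT}
\textstyle o_T=G\cdot T+m_p(2-a_p)+\sum_{\rm on}m_j(1-a_j).
\end{equation}

Put $\theta=\min\{1,2-a_p\}$, so that $O<2-\theta$. In (ii), let $F_p$ be the fiber of $\F_2$ through $p$. All centres on it other than $p$ are off, so $F_p\subseteq D$ forces $a_p>1$. Let $\mathcal T$ be the set of survivors outside $G$ and different from $F_p$. They are disjoint from $G$; in (ii) this follows from Lemma \ref{degree}. They also miss $p$. Indeed, in (ii) a horizontal survivor through $p$ has at least two on centres and no other multiple point, so \eqref{two} and \eqref{oT} would give $O\ge o_T\ge4-a_p-2\theta\ge a_p$.

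Let $Z\to Y$ be the blowup of the on centres which do not lie over $p$. Its exceptional curves outside $G$ form chains $[2,\dots,2,1]$, which we call \emph{tails}. On $Z$, the divisor $G$ is anticanonical and big, so the curves disjoint from it have a negative definite intersection matrix. In particular the members of $\mathcal T$ are $(-2)$-curves on $Z$, and the heavy ones carry off centres.

\begin{lemma}\label{tails}
(a) If $G$ is irreducible, there are $\#\mathcal T$ tails. In any case exactly one $(-1)$-curve of $X$ lies over each tail. There is exactly one other exceptional $(-1)$-curve, lying over $p$, unless $F_p\subseteq D$. In that case there are two, both in the fiber of $F_p$.

(b) Some off centre $z$ lies on all members of $\mathcal T$ if $G$ is irreducible, and on all sections in $\mathcal T$ otherwise. At most two members of $\mathcal T$ pass through $z$.
\end{lemma}
\begin{proof}
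(a) The components of $G$ on $Z$ are numerically independent. Indeed, a relation would involve both sections of $G$, so no tail would meet them. But a section in $\mathcal T$ meets each of them at least twice on $Y$, away from $p$, and it cannot be tangent to both at a node of their union.

Let $k$ be the number of survivors and $u$ the number of tails. Put $\iota=1$ if $F_p\subseteq D$, and $\iota=0$ otherwise. The components of $G$ and $R$, the members of $\mathcal T$, and the $(-2)$-curves in the tails are $k-\iota-u+\rho(Z)-1$ independent curves. Hence $k\le u+1+\iota$.

On the other hand, there is a $(-1)$-curve over each tail and one over $p$. If $\iota=1$, the fiber of $F_p$ contains a second one. Otherwise its only centres beyond $p$ would lie over $\hat E_p\cap F_p$, and $\hat E_p\subseteq D$ would meet $G$ twice. By \eqref{count}, equality holds everywhere.

(b) By a \emph{place} we mean a tail, or the fiber of $F_p$ if $F_p\subseteq D$. For a tail $q$ let $b_q$ be the weight of its last on centre, and for the fiber put $b_q=\theta$. Let $T$ be one of the curves named in (b). It is heavy: if $G$ is irreducible in (ii), the fibers in $\mathcal T$ are lines surviving on $\P^2$.

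Suppose $T$ has an off centre at $q$. Then the off centres at $q$ weigh at least $b_q$, and if $q$ is a tail, $T$ passes through its last on centre. So \eqref{oT} gives $o_T\ge2-\theta-b_q$. If $T$ is not a fiber and has off centres at two places $q,q'$, it gives $o_T\ge4-2\theta-b_q-b_{q'}$. For both estimates we use that the remaining on centres of $T$ have average weight at most $\theta$. This follows from \eqref{two} or from the bound $a_j\le1$, as a section in (ii) has at least four on centres and a fiber has two.

In the second case also $O\ge b_q+b_{q'}$, and averaging gives $O\ge2-\theta$, which is false. So each $T$ which is not a fiber has a single place. Suppose $T$ and $T'$ have no place in common, and let $q,q'$ be places of $T,T'$. Then $O\ge o_T+b_{q'}$ and $O\ge o_{T'}+b_q$, and averaging gives the same contradiction. Hence all these curves have off centres in one simple cluster, and they pass through the first of its off centres. Finally, three $(-2)$-curves through one point are not negative definite.
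\end{proof}

\begin{proposition}\label{p41}
In case (I), $\bar X$ is in one of rows 1--19 of Table \ref{t1}.
\end{proposition}
\begin{proof}
We have $\sum\cf(T)\delta_T<d$, so at most two survivors are singular. Let $C$ be one whose double point $p$ has the least weight. Formulas \eqref{off} and \eqref{oT} hold for every singular survivor $G$. They show that a survivor with no multiple off centre misses the double point of $G$ and is disjoint from $G$. By \eqref{off} and the choice of $C$, this applies to all other survivors when $G=C$. So we are in situation (i). Moreover $\mathcal T\ne\emptyset$, since otherwise $(\bar Y,C)$ is a descendant with elliptic boundary.

Suppose $\mathcal T=\{T_1,T_2\}$, with degrees $\delta_1\le\delta_2$. Then $T_1$ is smooth on $Y$ and misses any singular point of $T_2$. There are two tails. At the one containing $z$, both curves have the same contact $l$ with $C$, and contact at least $l+1$ with each other. At the other their contact is at least $\delta_1-l$. Thus $T_1\cdot T_2>\delta_1\ge\delta_1\delta_2/d$ on $Y$, which is impossible. So $\mathcal T=\{T\}$, and $T$ meets $C$ in one point $q$.

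\emph{Case 1: $T$ is singular.} It is smooth on $Z$, so its double point is $q$. Applying \eqref{off} to $T$ as well, we get $O<a_p<a_q$. So the weights along the tail are not all equal, and $z$ is a node of the tail. It follows that $T$ is cuspidal, $z$ is the third centre of the resolution of the cusp, and $d=C\cdot T=3$. A further centre over $z$ would make both $C$ and $T$ non-special, whereas $\cf(C)+\cf(T)<1$. So the weights over $q$ are $1,\frac12,\frac12$.

Let $w_p$ and $O_p$ be the total weights of the on and the off centres over $p$. Then $2a_p+w_p=\frac32$ and $a_p>\frac12+O_p$. Hence $w_p+O_p<a_p$, which means that $p$ is blown up only once.

The pencil spanned by $C$ and $T$ gives a rational genus one fibration. It has a fiber of type IV containing $T$, the singular fiber $C$, and fibers containing $R$ of total Euler number at least $8$. Since $4+1+8>12$, it is quasi-elliptic. A fiber of type IV then forces $\cha=3$, where the reducible fibers have types IV, IV$^*$ and II$^*$ \cite[Ch.\ V]{CD}. So $R$ has type $3\rA_2$ or $\rE_6$, and we get Example \ref{ex2}.

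\emph{Case 2: $T$ is smooth.} Then $X$ is as in Example \ref{ex1}. The off centres over $q$ weigh $\delta\kappa/N<1$. So the blowups over $E\cap T$ are inner, $\delta=1$ or $t=1$, and this weight equals $1-1/N\ge\frac12$. By \eqref{off}, the off centres over $p$ weigh less than $a_p/2$.

Suppose the cluster over $p$ does not contain $P_0$. Then its centres on $C$ form some $N_n$, with last weight $a$. If it had off centres, they would weigh at least $\max\{a,a_p-a\}$, so the cluster is $N_n$. If it contains $P_0$, it is continued by inner blowups, since otherwise $x\,L\cdot A_p\le s'L\cdot A_p\le a_p/2$.

For $N_n$ put $j=n+1-d+\delta=-C^2-2\ge1$. Then \eqref{dP} reads
\[j(N-1)<d-\delta+\delta t .\]
If $d-\delta=1$, then \eqref{dP} excludes $x/e\le\frac13$, so the cluster over $p$ is $N_1$. In each of the following cases we get a fibration of height at most $3$.
\begin{itemize}
\item $\hgt(\bar Y)=1$ and $\delta<d/2$. Use $F$, which has $F\cdot T=0$.
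\item $T\cdot R=0$, or $\delta=2$ and $T\cdot R=1$. Use $T$ minus the first $\delta-2$ centres over $q$. This covers $Y=\P^2$ and $(d,\delta)=(8,4)$. It also covers $(4,2)$, unless $T$ meets both components of type $\rA_1$ of $2\rA_1+\rA_3$.
\item $(d,\delta)=(5,4)$. Number the chain $R$ so that $T$ meets $R_2$. The $(-1)$-curve $\ell$ of $Y$ meets $R_3$ and misses $T$. Use $C+3\ell+2R_3+R_4$ on $X$.
\item $(d,\delta)=(4,3)$. Use $-K_Y-2E_p$.
\item $(d,\delta)=(3,2)$ and $Y$ is not of type $3\rA_2$. Use $-K_Y+\ell-2E_p$, where $\ell$ is a $(-1)$-curve with $\ell\cdot R=1$.
\item $d=2$ and $T\cdot R\le2$. After blowing up $p$, use $C+2T+V$, where $V\subseteq R$ meets $T$. If $T\cdot R=2$, choose $V$ to be a tip of $R$. This is possible because the two local corrections to $T^2$ add up to $\frac32$.
\item The cluster over $p$ is $P_0$, and $Z$ or $Y$ has type $3\rA_2$. Resolve the cusp on that surface and use $C+3\ell+2V+V'$. Here $\ell=E$ or $T$, respectively, and $V+V'$ is a chain $\rA_2$ meeting $\ell$.
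\end{itemize}
The remaining triples $(Y,C,T)$ are those described in Example \ref{ex1}.

For clusters $N_n$ with $\delta\ge2$, we have $\delta\ge d/2$, so $j=s=t=1$. This gives rows 1--7. For $(d,\delta)=(3,1)$ we get $j=1$ and $s\le2$, or $j=2$ and $s=t=1$. This gives rows 8--10. For $(2,1)$ we get $j=s=1$, which gives rows 11 and 12.

If the cluster contains $P_0$, then $C$ is cuspidal and $d-\delta\ge2$. So $\cha=3$, and $(d,\delta)$ is $(6,3)$, $(3,1)$, $(8,6)$ or $(5,3)$. In the first two cases $x/e\le\frac27$. Then \eqref{dP} gives $(s,t)=(k,1)$ or $(1,k)$, respectively, with $x/e>k/(3k+2)$. These are rows 13 and 14. In the last two cases it gives $s=t=1$, and $x/e>\frac3{10}$ or $x/e>\frac3{11}$. These are rows 15--17.
\end{proof}

\begin{proposition}\label{p42}
In case (III), $D$ contains no $2$-section. If $D$ contains at least five sections, no two heavy ones are joined.
\end{proposition}
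\begin{proof}
Otherwise we are in situation (ii), and either $G$ is irreducible or $\mathcal T$ contains two sections.

Suppose $\mathcal T$ contains two sections $T_1,T_2$. Put $\eta=(T_1+T_2)\cdot\Sigma\le1$. Their degrees on $\F_2$ add up to $8+2\eta$, and they meet $2+\eta$ times. On $Z$ they meet once, so they share $1+\eta$ on centres. Let $c$ be the total weight of these, and define $w_p,O_p$ as in the previous proof. The on centres not over $p$ weigh $8-2a_p-w_p$, and $o_{T_i}<a_p-O_p$. Adding the equalities $L\cdot T_i=0$ gives
\[2\eta+w_p+2O_p<c .\]
By \eqref{two}, $\eta=0$. If $z$ lies over a tail then $c\le O<a_p$, and if $z\in F_p$ then $c\le2-a_p<a_p$. So $w_p+O_p<a_p$, and $\hat E_p$ is a $(-1)$-curve meeting $G$ twice. Hence $G$ is a special $2$-section.

So in any case $G$ is a conic in $\P^2$ missing $o$. The curve $\hat E_p$ is the line through $o$ and the next centre $o'$ over $o$. The sections in $\mathcal T$ miss $p$, so they are conics through $o$ and $o'$. A fiber in $\mathcal T$ cannot share both an on centre and $z$ with a section. So by Lemma \ref{tails}, $\mathcal T$ consists of one or two conics, and there are as many tails.

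If there is one conic, it has contact $4$ with $G$. If there are two, they share exactly one on centre, so their contacts with $G$ at the two tails are $(4,0)$ and $(1,3)$. Let $T_1$ be a conic with contact $4$, and take the pencil spanned by $G$ and $T_1$. The only possible horizontal components of $D$ are the fourth exceptional curve of that tail, the line $\hat E_p$, and $T_2$. Their degrees are $1$, $2$ and $3$. If $T_2$ is present, then $\hat E_p\not\subseteq D$ and $G$ carries just seven centres. So the fourth exceptional curve meets both $G$ and $T_1$, and it is not in $D$ by Lemma \ref{degree}. Thus the height is at most $3$ in both cases.
\end{proof}

\section{Fibrations with a 2-section}\label{s5}

In this section case (II) holds, $C\subseteq D$ is a $2$-section, and $b=-C^2$. Centres are those of $X\to X_C$. By Lemma \ref{bis}(a), a degenerate fiber of $X_C$ with $m+1$ components has one of two types.
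\begin{itemize}
\item Type A is a chain $W_0+\dots+W_m=[1,2,\dots,2,1]$, meeting $C$ in both tips.
\item Type D has a unique $(-1)$-curve. It has multiplicity $2$ and meets $C$, and the other components form $\rD_m$, where $\rD_2=2\rA_1$ and $\rD_3=\rA_3$.
\end{itemize}
We have $K_{X_C}^2=4-b$, so $\sum m=4+b$. If a smooth fiber of $X_C$ carries a centre, it becomes a $(-1)$-curve meeting $C$ twice, so $C$ is special. A fiber with a centre at a smooth point of a component of multiplicity one has positive excess. A fiber of type A has positive excess too, unless it is $[1,1]$ and is blown up over its node; then both tips are neighbours of $C$.

Let two sections of $D$ meet $l$ times on $X_C$. By Lemma \ref{bis}(b), $l\ge1$. Squaring their difference gives
\begin{equation}\label{dist}
\textstyle\sum\Delta=2l+2 ,
\end{equation}
where the sum runs over the fibers. In type A, $\Delta$ is the distance between the components which the two sections meet. In type D it is $1$ if these components are distinct, and $0$ otherwise.

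\begin{lemma}
$D_{\rm hor}$ consists of $C$ and exactly two sections.
\end{lemma}
\begin{proof}
Suppose there is a second $2$-section $C'$. We may assume that $C$ is special. On $X_C$ we have $K^2=1$, $K\cdot C'=-2$ and $C'^2=2p_a(C')$. If $C'$ were smooth there, Lemma \ref{bis}(a) would contradict minimality. The class $E=K+C'$ has $E\cdot F=0$, so $2p_a(C')-3=E^2\le0$. Hence $p_a(C')=1$ and $E$ is a vertical class. Thus $C'$ has one double centre $z$ and, being heavy, at least one more centre.

Assume that $D$ also contains a section $T$. Then $C'$ is special and has exactly one more centre $z'$. Exchanging $C$ with $C'$ exchanges $E_z$ with $F-E_z$, so we may assume that $z\in T$. Then $z'\notin T$, as $T\cdot C'\le2$ on $X_C$. The curve $\hat E_z$ lies in $D$. It carries $z'$, it is a neighbour of $C'$, and it must be separated from $T$. So it is heavy, and $C'$ is not special, a contradiction.

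So $D_{\rm hor}=C+C'$. The fiber through $z$ has excess $1$, and the other degenerate fibers have excess $0$, so they are of type D. In such a fiber the first centre lies on the $(-1)$-curve. It cannot lie on $C'$, as this would make $C$ non-special. Hence $C'$ has a centre over $z$, and $\hat E_z\subseteq D$.

Let $U$ be the fiber component of $X_C$ through $z$. Since $C'\cdot U=2$, it is a $(-1)$-curve or a whole fiber. In the first case $U$ joins $\hat E_z$ with $C$. Separating $\hat E_z$ from $C'$ then makes it heavy, which is impossible. In the second case $E$ lies in a fiber of type D. It is the $(-1)$-curve of that fiber, because $E\cdot V=C'\cdot V\ge0$ for its $(-2)$-curves $V$. These curves and $\hat E_z$ give $\cf(C')\ge1/(3-1-\frac12)=\frac23$, contrary to \eqref{cf}.

It remains to exclude three sections $T_1,T_2,T_3$. In that case $C$ is special, $\sum m=7$, and no two sections are joined. So every degenerate fiber has positive excess, and there are at most three of them.

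Suppose no centre lies on all three sections. The common centres of the three pairs lie in three distinct fibers, each of excess $1$. None of these is smooth on $X_C$, because a $(-1)$-curve cannot meet $C$ twice and a section too. In type A the common centre lies on a tip, which becomes a neighbour of $C$. So at least two of the fibers have type D. This contradicts \eqref{dist} for the pair whose common centre lies in the third fiber.

So some centre $z$ lies on all three. As $\sum m=7$, one more fiber does not suffice for \eqref{dist}. Hence there are two more, and the cluster over $z$ is simple. To separate three sections, its $(-1)$-curve must meet two of them, say $T_1$ and $T_2$, which then share at least two centres. The three sums \eqref{dist} add up to at least $14=2\sum m$. So both other fibers have type A, and $z$ is the only centre which $T_3$ shares with $T_1$ or $T_2$.

Being heavy, $T_3$ has a second centre, on a tip of one of those two fibers. That tip joins $C$ with all the inner components of the fiber. So $T_1$ and $T_2$ meet the other tip. It cannot be a $(-1)$-curve, as it meets three heavy curves. Separating it from $T_1$ and $T_2$ by its only cluster creates a cycle in $D$, a contradiction.
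\end{proof}

\begin{proposition}\label{p5}
If $D$ contains a $2$-section in case (II), then $\bar X$ is as in Example \ref{ex3}.
\end{proposition}
\begin{proof}
Let $T_1,T_2$ be the sections, and put $\mathbf c=(\cf(C),\cf(T_1),\cf(T_2))$. By \eqref{cf}, $2c_1+c_2+c_3<2$. Let $z$ be a common centre, lying in a fiber $F_z$.

Let $\nu$ be the number of degenerate fibers of excess $0$. They have type D, give each $T_i$ a neighbour, and contain no centre on $T_i$. So $\nu\le2$. By \eqref{dist} there is a fiber $F'$ of type A with $\Delta'\ge2$; let $m'+1$ be its length. By \eqref{excess}, $F_z$ and $F'$ have excess $1$, and there are no further degenerate fibers. We have
\begin{equation}\label{b}
\textstyle b=2l-2+\sum(m-\Delta).
\end{equation}
Each tip of $F'$ carries at most one cluster, and $F'$ has no other centres. Suppose $T_2$ has a centre on a tip. That tip joins $C$ with the inner components, so $T_1$ meets the other tip. The latter is a $(-1)$-curve of $X$, since $D$ has no cycles and $T_1$ is not joined with $C$.

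If $l\ge3$, none of $C,T_1,T_2$ is special. So $l\le2$.

\emph{Case 1: $z$ is the only common centre.} Both sections need a second centre, and the cluster over $z$ is simple. So we may assume that $T_1$ has one over $z$, $T_2$ has one on $W_{m'}$, and $T_1$ meets $W_0$. Then $\hat E_z$ is a neighbour of $T_2$. So $F_z$ is not of type A, as otherwise $T_2$ would be joined with $C$.

If $l=2$, the sections are neighbours and $C$ is special. Then \eqref{b} gives $\nu=1$, so $\mathbf c\ge(\frac37,\frac12,\frac23)$, which is impossible. Thus $l=1$. On $X_C$, the divisor $T_1+T_2$ is a fiber of a fibration whose height is one plus twice the number of fibers of type D. So there are at least two such fibers.

If $F_z$ is smooth on $X_C$, then $\nu=2$, and again $\mathbf c\ge(\frac37,\frac12,\frac23)$. So $F_z$ has type D and $\nu\ge1$. Then $T_2$ is the second curve of a chain with weights at least $[2,3,2,3]$. Hence $\cf(T_1)+\cf(T_2)\ge\frac25+\frac{12}{19}>1$, and $C$ is special. Now \eqref{b} and \eqref{dist} give $\nu=1$ and $m'=3$. Since $W_3$ is the only neighbour of $C$, the fiber $C+3W_3+2W_2+W_1$ has height $3$.

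\emph{Case 2: $l=2$ and there are two common centres.} They are $z$ and a centre $z'$ over $z$. If $\nu=2$, or if the sections are joined, then \eqref{b} gives $b\ge4$, and none of the three curves is special. So $\nu\le1$, a fiber of excess $0$ has $(m,\Delta)=(2,1)$, and $\Delta'=6-\nu$. We may also assume that $T_1$ meets $W_0$ and that $W_0\not\subseteq D$.

Contract $X_C$ to $\F_1$ so that $T_1$ becomes the negative section, and then contract $T_1$. The curve $C$ becomes a conic. The curve $T_2$ becomes a cubic which has contact $6-\nu$ with $C$ at a point $q$, and which passes through a ramification point of $C\to\P^1$ if $\nu=1$. The fiber $F'$ meets $C$ in two distinct points. So we may take coordinates as in Example \ref{ex3}, with $x=y+1/y$ on $C$. The equation $Q(x)y+P(x)$ of $T_2$ restricts on $C$ to $y^3$ if $\nu=0$, and to $y^2(y-1)$ if $\nu=1$. Hence it is
\[(x^2-1)y-x\quad(\nu=0)\qquad\text{or}\qquad(x^2-x-1)y-(x-1)\quad(\nu=1).\]
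The sections are tangent, so $Q$ has a double root. Thus $\cha=2$ if $\nu=0$, and $\cha=5$ if $\nu=1$.

The fiber $F_z$ is not of type D. For $\nu=0$ this is because $x=1$ is not a branch point of $C\to\P^1$. For $\nu=1$ we would have $b\ge5$ and $\mathbf c\ge(\frac35,\frac25,\frac25)$.

Suppose $F_z$ has type A. Then $z$ lies on a tip $U$, and $C+U+\hat E_z$ is a chain in $D$. We exclude the following possibilities in turn.
\begin{itemize}
\item If $F_z\ne[1,1]$ on $X_C$, or if its node is blown up, then $\cf(C)\ge\frac23$. Any other centre on its second tip creates a cycle in $D$.
\item If $\nu=1$, then $\mathbf c\ge(\frac35,\frac25,\frac25)$.
\item If $m'>6$, then $\mathbf c\ge(\frac35,\frac13,\frac7{15})$.
\item A centre on $W_6$ gives $\cf(C)\ge\frac{21}{31}$.
\item A centre over $z'$ joins $C$ with a section, or makes all three curves non-special.
\end{itemize}
What remains is row 20.

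Suppose $F_z$ is smooth on $X_C$, so $C$ is special. If $\nu=0$, then $m'=7$, and $C+3W_7+2W_6+W_5$ has height $3$. So $\nu=1$, $m'=5$, and $X$ dominates the surface in row 21. Since $C$ is joined with no section, further clusters can only begin at $T_2\cap W_5$ or on $\hat E_{z'}$.

One blowup at $T_2\cap W_5$ gives row 22, and a second one there makes $C$ non-special. A centre on $\hat E_{z'}$ away from the sections gives $\cf(T_1),\cf(T_2)\ge\frac23$. A centre on a section gives row 23, and any centre over it again gives $\cf(T_1),\cf(T_2)\ge\frac23$. Finally, the blowups of rows 22 and 23 cannot both occur, because $\frac{12}{13}+\frac47+\frac6{11}>2$.
\end{proof}

\section{Fibrations with sections only}\label{s6}

Now assume that (II) or (III) holds and that $D_{\rm hor}$ consists of sections. Take four of them, $T_1,\dots,T_4$, and blow up their common points. Then contract vertical $(-1)$-curves meeting at most one of the four, for as long as possible. Call the resulting surface $S$.

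A degenerate fiber of $S$ is a chain $[1,(2)_{m-1},1]$. One tip, $W_{ij}$, meets $T_i$ and $T_j$, and the other, $W_{kl}$, meets $T_k$ and $T_l$. We say that the fiber is \emph{split}, of type $ij|kl$ and length $m$. The split fibers lie over the points where the cross-ratio of the four sections equals $0$, $1$ or $\infty$, and $m$ is the ramification index there.

Let $g$ be the degree of the cross-ratio. If $g>0$, there are at least three split fibers. If the cross-ratio is separable, there are at least $g+2$, by the Hurwitz formula. Let $U_{ij}$ be the sum of the divisors $mW_{ij}+(m-1)V_1+\dots+V_{m-1}$ over all fibers $W_{ij}+V_1+\dots+V_{m-1}+W_{kl}$. On $S$ we have
\begin{equation}\label{rel}
\textstyle T_i^2=-g,\qquad2K+\sum T_i=(g-4)F,\qquad2U_{ij}=gF+T_k+T_l-T_i-T_j .
\end{equation}
Let $\Lambda$ be the total weight of the centres over $S$, where those lying on no $T_i$ are counted twice. The second equality gives
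\begin{equation}\label{Lambda}
\Lambda<2(4-g).
\end{equation}
In particular $g\le3$.

\begin{proposition}\label{p61}
If $D_{\rm hor}$ consists of four sections, then $\bar X$ is in row 13, 16 or 17 of Table \ref{t1}.
\end{proposition}
\begin{proof}
The total excess is $3$, and at least three of the sections are heavy. A common point of two sections on $X$ will be called a \emph{node}. A fiber of $S$ is \emph{full} if all its components come from $D$. A full fiber contributes at least $2$ to $\Lambda$.

For a fiber, let $w$ be its excess plus the number of pairs of sections which are joined within it, nodes included. By Lemma \ref{degree}, $\sum w\le5$. A degenerate fiber of excess $0$ is split of length $1$ and joins two pairs. So every split fiber has $w\ge1$.

A full fiber has $w\ge2$. Indeed, otherwise it has two $(-1)$-curves and joins no pair. But then at least two sections have no centre on it, and they are joined.

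Lemma \ref{bis}(b) has the following consequence.
\begin{itemize}
\item[$(*)$] If $T_1$ and $T_2$ are the tips of a bisection $G$, then some vertical class on $X$ is disjoint from $G$ and meets both $T_3$ and $T_4$.
\end{itemize}

If $g=0$, then $S=\P^1\times\P^1$ and $X$ has at most three degenerate fibers. So the second ruling has height at most $3$. Hence $g\ge1$.

Suppose a non-split fiber is full. Then $\sum w=5$, so two pairs are joined. The full fiber has positive excess, so it joins at most one of them. The other pair is joined in one of exactly three split fibers, each with $w=1$, hence by a node on a smooth fiber. So $g=1$, contrary to $(*)$. Thus no smooth fiber of $S$ comes from $D$.

If the type $ij|kl$ has just one fiber, then $\Phi_j=T_i+U_{ij}$ is a fiber of another fibration of $S$. Among the $T$'s and the components of split fibers, it meets only $T_j$, $g$ times, and each $W_{ab}$ with $j\notin\{a,b\}$, once. It gives a fibration of $X$ if all nodes lie on $T_j$. In that case
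\begin{equation}\label{Phi}
\Phi_j\cdot D=g+\#\{W_{ab}\subseteq D:\ j\notin\{a,b\}\}.
\end{equation}

\emph{Case $g=1$.} If there is a node, say $T_3\cap T_4$, then $W_{12}$ passes through it and so is not in $D$. If there is none, some fiber is not full by \eqref{Lambda}, so again we may assume $W_{12}\not\subseteq D$. In both cases $\Phi_3\cdot D\le3$.

\emph{Case $g=2$.} At most one fiber is full, and by $(*)$ there is at most one node. A fourth split fiber can occur only if one of the split fibers has excess $0$, and hence length $1$. So we may assume that the types $13|24$ and $14|23$ have one fiber each, and that any node is $T_3\cap T_4$.

Suppose there is a node. After undoing its blowup, the third degenerate fiber is $W_{12}+W_{34}=[1,1]$, and $\Psi=T_3+T_4$ is a fiber of a fibration. Let $\mu\le3$ be the number of curves among $W_{13},W_{24},W_{14},W_{23}$ which lie in $D$. Then $\Psi\cdot D\ge4$ forces $W_{34}\subseteq D$, since otherwise $\Psi\cdot D=\mu$. Likewise $(\Phi_3+\Phi_4)\cdot D\ge8$ forces $W_{12}\subseteq D$. So this fiber is full and does not contain the node. It has excess $1$, so it joins $T_1$ with $T_2$ through $W_{12}$. This contradicts $(*)$.

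So there is no node. If there are three split fibers, two of them contain curves $W_{ab},W_{ac}\not\subseteq D$, and \eqref{Phi} gives height at most $3$.

If there are four, the one of excess $0$ is full, and it adds $1$ to each $\Phi_j\cdot D$. Each of the others has at most one tip in $D$. By \eqref{Phi} we may assume that these tips are $W_{12},W_{13},W_{23}$. By \eqref{rel},
\begin{equation}\label{tri}
2(U_{12}+U_{13}+U_{23})+T_1+T_2+T_3=3gF+3T_4 .
\end{equation}
All curves on the left come from $D$. Let $\Lambda_0\ge2$ be the contribution of the full fiber to $\Lambda$. Taking $L$-degrees on $S$ gives $12\le5(\Lambda-\Lambda_0)+\Lambda_0<12$, a contradiction.

\emph{Case $g=3$.} Now $\Lambda<2$, so no fiber is full. Let $t_i$ and $w_{ij}$ be the $L$-degrees of $T_i$ and $W_{ij}$ on $S$. Then $\sum t_i\le\Lambda$. For a fiber of length $3$ whose inner components come from $D$ and carry no centres, \eqref{rel} gives
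\begin{equation}\label{w}
w_{ij}=1+\tfrac16(t_k+t_l-t_i-t_j)>\tfrac23 .
\end{equation}

Suppose the cross-ratio is separable. Then there are five split fibers, each with $w=1$. Two of them are smooth on $X$ and contain the nodes $T_1\cap T_2$ and $T_3\cap T_4$. The others have lengths $3,3,1$, and each has centres on at most one section. So each of them serves one of three heavy sections. Two of these sections have $t>\frac23$ by \eqref{w}. So the third one, say $T_1$, has $t_1<\frac23$, and it has a centre on $W_{12}$. One of $t_3,t_4$ exceeds $\frac23$, so $t_1+t_2<\frac43$. Now \eqref{rel} gives $w_{12}=1+\frac12(t_3+t_4-t_1-t_2)>\frac23$. Each of the three clusters thus weighs more than $\frac23$, contrary to $\Lambda<2$.

(In this paragraph and below, a cluster on $W_{ij}$ contributes at least $w_{ij}$ to $\Lambda$. If it has more than one centre, it contributes at least $\frac32w_{ij}$. Indeed, its later centres weigh at least as much as the first, and if one of them lies on $W_{ij}$ then none lies on a section. In the paragraph above $w_{12}>0$ and $w_{12}\geq 1-\frac12(t_1+t_2)$; together with \eqref{w} and $\Lambda<2$ this forces the two clusters in the fibers of length $3$ to be single points, which is why $t=w$ for them. To see it, suppose one is not. Then these two clusters contribute more than $\frac53$, so $t_1,w_{12}<\frac13$. Hence $t_2>1+t_3+t_4$, and $T_2$ has a cluster in a fiber of length $3$. The other such cluster then contributes more than $\frac23$, and $\Lambda>t_1+t_2+\frac23>2$.)

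So $\cha=3$, and there are three split fibers, each of excess $1$. Suppose there is no node. By \eqref{Phi} we may assume that $W_{12},W_{13},W_{23}\subseteq D$. Then \eqref{tri} gives $18\le7\Lambda$, which is false. So $T_3$ meets $T_4$, say.

Each of the fibers $13|24$ and $14|23$ carries at most one cluster. Such a cluster begins at a point where a tip meets a section. If $T_1$ met $T_2$, the third fiber would carry no centre, and only two sections could be heavy. So $T_1\cdot T_2=0$, and the third fiber has at most one cluster, on $W_{12}$. One of $T_3,T_4$ is heavy, so we may assume that $T_3\cap W_{13}$ is a centre. By \eqref{Phi} for $j=3$, either $W_{12}$ or $W_{14}$ lies in $D$.

Undo the blowup of the node. Then contract $W_{12}$, the component $V$ next to it, and $T_2$. We get a surface of type $3\rA_2$ on which $T_1$ is a cuspidal anticanonical curve $C$. This contraction is the cluster $P_0$, with $E_3=W_{12}$.

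Suppose $W_{23}\subseteq D$, so that $W_{12}\subseteq D$ and $t_4=0$. By \eqref{rel}, $2w_{12}+L\cdot V=1+\frac12(t_3-t_1-t_2)$. Hence
\[\Lambda\ge w_{13}+w_{23}+w_{12}+L\cdot V\ge2-\tfrac13t_3+\tfrac12+\tfrac14(t_3-t_1-t_2)>2,\]
which is false.

Suppose $W_{14}\subseteq D$. By \eqref{w}, $t_1+3(w_{13}+w_{14})\ge6$. If its cluster begins on $T_4$, then $\Lambda\ge t_1+w_{13}+w_{14}\ge2$. If it begins on $T_1$ and has more than one centre, then $3\Lambda\ge(t_1+w_{13})+2(\frac32w_{14}+w_{13})\ge6$. So it is the single point $T_1\cap W_{14}$.

Thus $X$ is as in Example \ref{ex1}, with $E=W_{13}$, $T=T_3$ and $\delta=3$. If $W_{14}\not\subseteq D$, then $d=6$ and $x/e\le\frac27$, and \eqref{dP} reads $\frac xe(3s+2t)>\kappa$. If $W_{14}\subseteq D$, then $d=5$ and $x/e\le\frac13$, and it reads $\frac xe(6s+5t)>3\kappa$. In both cases all blowups are inner and $t=1$. We get row 13, or one of rows 16 and 17.
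\end{proof}

\begin{proposition}\label{p62}
$D_{\rm hor}$ cannot consist of five or more sections.
\end{proposition}
\begin{proof}
Suppose it does, and let $T_1,\dots,T_h$ be the heavy sections, where $h\in\{4,5\}$. No two are joined, by \eqref{cf} and Proposition \ref{p42}. The total excess is at most $h$.

A degenerate fiber which is not split for some heavy quadruple has centres on three of its sections, so it has excess at least $2$. Suppose $g=0$ for a heavy quadruple. Then there are at most two degenerate fibers. Every other section is then contracted by the second ruling of $S$, because otherwise it would have centres in at least three fibers. This gives height at most $2$. So $g\ge1$ for all heavy quadruples, and there are at least three degenerate fibers.

Say that a fiber \emph{detaches} $T_i$ if one of its vertical classes meets $T_i$ and no other heavy section. Let a fiber have $s$ $(-1)$-curves, $s_2$ of which meet two heavy sections. Deleting the $(-1)$-curves from the tree formed by the fiber and the heavy sections separates the latter, so $h\le1+s+s_2$. Each detached section uses one of the other $s-s_2$ curves. Hence
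\begin{equation}\label{det}
\text{a degenerate fiber of excess }c\text{ detaches at most }2c+3-h\text{ sections.}
\end{equation}

\emph{Case $h=5$.} Let $g_i$ be the degree for the quadruple omitting $T_i$, and put $\sigma=\frac12\sum g_i$. Let $g_{ij}$ be the number of vertical classes meeting exactly $T_i$ and $T_j$. The equalities $g_i=g_{jk}+g_{lm}$ give $g_{ij}=\sigma-g_i-g_j$. Moreover $-T_i^2\ge\sigma-g_i$, with equality if $T_i$ is never detached.

By \eqref{det} some section is never detached, so $\sigma\ge4$. Four sections are special, so $2\sigma\ge4(\sigma-3)+1$ and $\sigma\le5$. Since $g_{ij}\geq0$, the sequence $(g_i)$ is $(1,1,2,2,2)$, $(2,2,2,2,2)$ or $(1,2,2,2,3)$, up to order.

Intersecting pairs $ij$ cannot occur in one fiber. In all three cases $g_{1j}>0$ for every $j$, so there are at least four degenerate fibers. A fiber of excess $1$ has $s_2=2$. So it contains two disjoint pairs and gives a neighbour to the fifth section.

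In the first case three sections must be detached, while \eqref{det} allows only two. In the second case all ten pairs occur, so there are five fibers of excess $1$. They give five neighbours, and $\sum\cf(T_i)\ge2$ by convexity of $\frac2{6-k}$. In the third case $T_1^2\le-4$, and $g_{5j}=0$ for $j=2,3,4$. Two of the fibers containing the pairs $12,13,14$ have excess $1$, and both give a neighbour to $T_5$. So neither $T_1$ nor $T_5$ is special, which is impossible.

\emph{Case $h=4$.} Now (III) holds and all degenerate fibers are split. Their excesses are $(2,1,1)$, or they are $(1,1,1,1)$ and the cross-ratio is separable of degree $2$.

We use the $\F_2$-model. Put $\eta=\Sigma\cdot\sum T_i\le1$, and if $\eta=1$ let $T_4$ meet $\Sigma$. On $\F_2$ we have $T_i\cdot T_j=2$, except that $T_i\cdot T_4=2+\eta$. Call a centre private, double, triple or quadruple, according to the number of heavy sections through it. Let $n$ be the number of quadruple centres, $\tau_l$ the number of triple ones missing $T_l$, and $g_{ij}$ the number of double ones on $T_i\cap T_j$. Then
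\[g_{ij}=T_i\cdot T_j-n-\tau_k-\tau_l,\qquad g=4+\eta-2n-\textstyle\sum\tau_l .\]
On $X$, the number $-T_l^2$ equals $g+\tau_l$ plus the number of private centres on $T_l$.

A fiber with a triple centre is split, so it has a double centre over that one. Hence $\tau_l>0$ implies $n+\tau_l\le1$ when $\eta=0$ or $l=4$. If $\eta=1$, then Lemma \ref{bis}(b) for $\Sigma+T_4$ shows that any two of $T_1,T_2,T_3$ share a centre not on $T_4$. So $n+\tau_l\le1$ for $l\le3$. It follows that $n\le1$, and that $\tau_l\le1-n$ for all $l$.

Consider a fiber of excess $1$ with a private centre on $T_l$. Its tip $W_{ij}$ is a $(-1)$-curve, and its only cluster over $S$ begins at $T_l\cap W_{kl}$. Looking at the component met by $\Sigma$, we get the following alternative.
\begin{itemize}
\item[$(**)$] Either this fiber joins $\Sigma$ with $T_k$, or all its centres on more than one heavy section are double centres on $T_k\cap T_l$.
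\end{itemize}
By Lemma \ref{degree}, $\Sigma$ is joined with a heavy section in at most one fiber, and in no degenerate fiber if $\eta=1$.

Let $n=1$, so $g=2+\eta$ and all $g_{ij}>0$. In the fiber with the quadruple centre, some $(-1)$-curve on the side of $\Sigma$ separates no heavy sections. So this fiber has excess $2$, and it has private centres on at most two sections. Each of the other two fibers contains both pairs of its type. If $\eta=0$, all four sections need private centres, contrary to $(**)$. If $\eta=1$, each of those two fibers attaches a branch with at least two components to $\Sigma$, and the third branch is the heavy curve $T_4$. This is not log terminal. So $n=0$.

If $g=3$, all split fibers have length $3$ and a triple centre exists. So two sections meet at least four times on $\F_2$, which is false.

Let $g=1$. Triple centres missing different sections lie in different fibers. So $\eta=0$, each of the three fibers has a triple centre, and all four sections need private centres. By $(**)$ and \eqref{det}, one fiber of excess $1$ joins $\Sigma$ with a heavy section, and the fiber of excess $2$ has private centres on three sections. All three $(-1)$-curves of the latter lie over these centres. So it joins $\Sigma$ with the fourth section, a contradiction.

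Let $g=2$. Some fiber with a triple centre has length $1$, by the formula for $g_{ij}$. So there are four fibers $F_1,\dots,F_4$ of excess $1$, and $F_l$ detaches $T_l$. It does so by a private centre if $\tau_l=0$.

If $\eta=0$, we may take $\tau=(1,1,0,0)$. Then $g_{12}=2$, $g_{34}=0$, and the other $g_{ij}$ equal $1$. The fibers $F_1$ and $F_2$ have length $1$, so they are of the same type. Hence one of $F_3,F_4$ contains the pair $12$, and the other contains two pairs. By $(**)$ both join $\Sigma$ with a heavy section, which is impossible.

If $\eta=1$, then by $(**)$ each fiber contains just one pair. So $\tau\ne(1,1,1,0)$, and we may take $\tau=(1,1,0,1)$. The fibers $F_1,F_2,F_3,F_4$ then contain the pairs $24,14,34,12$, with lengths $2,2,1,1$. So $T_3$ has three branches, of lengths at least $2,2,1$, and $T_4$ has two neighbours. Hence $\sum\cf(T_i)\ge\frac23+\frac67+\frac12>2$, a contradiction.
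\end{proof}

\section{Computation of the height}\label{s7}

\begin{proposition}\label{p7}
The surfaces in Table \ref{t1} have no descendant with elliptic boundary. They have height $4$, except in row 19, where the height is $6$.
\end{proposition}
\begin{proof}
\emph{Upper bounds.} In Example \ref{ex1} with $\hgt(\bar Y)=1$, pull back a fibration realizing that height. In its other rows use the fiber $T$ if $\delta=2$, and a fiber $[2,1,2]$ with middle component $T$ if $\delta=1$. In row 18 use the fiber $[3,1,2,2]$ formed by $T$, the line of the cubic, and two components of $R$. In row 19 use a conic bundle of $Y$, and in Example \ref{ex3} use $x$.

\emph{Lower bounds.} Let $F$ be any fiber, and let $f=(F\cdot H)_H$, where $H$ runs over the components of $D$. Let $B$ be the inverse of minus the intersection matrix of $D$. Decomposing $F$ along $\pi^*K_{\bar X}$ and $D$, the equality $F^2=0$ becomes
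\begin{equation}\label{quad}
\textstyle2-\sum\cf(H)f_H=\sqrt{K_{\bar X}^2\cdot f^{\top}Bf}.
\end{equation}
By the triangle inequality it implies $\sum f_H\lambda_H\ge2$, where $\lambda_H=\cf(H)+(K_{\bar X}^2B_{HH})^{1/2}$. Suppose first that $F\cdot D\le3$.

In rows 4, 18 and 20--23, $K_{\bar X}^2$ equals $\frac1{143},\frac1{15},\frac2{21},\frac2{15},\frac2{455},\frac5{231}$, respectively, and all $\lambda_H<\frac23$.

For rows 1--3 and 5--8, the vectors $f$ with $\sum f_H\lambda_H\ge2$ are listed below. Here $V$ is the neighbour of $C$ over $p$, $E'$ is the other neighbour of $E$, and $T'$ is a neighbour of $T$. None of them satisfies \eqref{quad}.
\[\begin{array}{c|c|l}
\text{row}&K_{\bar X}^2&f\\\hline
1,3,5&\frac1{115},\frac2{119},\frac2{77}&3C\\
2&\frac3{95}&3C,\ 2C+E,\ 2C+E',\ 2C+V,\ 2C+T,\ C+2E,\ C+E+V\\
6&\frac1{22}&3C,\ 2C+T,\ C+2T\\
7&\frac1{35}&3T,\ 2T+C,\ 2T+T'\\
8&\frac1{85}&3C,\ 2C+T,\ C+2T,\ 3T,\ 2C+V,\ 2C+T',\ C+T+V
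\end{array}\]

In rows 9--12, blowing up only the cluster over $p$ gives a surface $X_0$ of degree $1$. It has type $4\rA_2$, $8\rA_1$ or $4\rA_1+\rD_4$; let $R_0$ be the sum of its $(-2)$-curves. Let $m_j$ be the multiplicities of $F$ at the centres of $X\to X_0$, and put $\alpha=F\cdot A_q$. Let $-r$ be the square of the projection of $F$ to the span of $R_0$ on $X_0$. Then
\[r=(2+\textstyle\sum m_j)^2-\sum m_j^2 .\]
This is at least $4+8\alpha+2\alpha^2$ if $s=1$, and at least $4+16\alpha+10\alpha^2$ if $s=2$.

In rows 9 and 10 we have $r\le\frac23(3+s\alpha)^2$. So $\alpha=0$, and then all $m_j=0$. This is impossible, as $4\rA_2$ has height $4$.

In rows 11 and 12, $-K_{X_0}\equiv T+\frac12R_1$, where $R_1$ is the sum of the four $(-2)$-curves meeting $T$. Let $y$ and $h$ be the degrees of the image of $F$ on $R_1$ and on $R_0-R_1$. Adjunction gives $y+2F\cdot T=4$. Moreover $y-\alpha+F\cdot T+h\le3$ and $r\le\frac12y^2+2h^2$. If $\alpha=0$, these give $r\le2$. If $\alpha=1$, they give $h\le1$ and $r\le10$. In any case they give $r\le26$. All three contradict the lower bound for $r$.

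In rows 13--17 we have $h^2(\mathcal T_X(-\log D))\ne0$. Indeed, this holds for the log resolution of $(Z,C)$ by \cite[Theorem E(e)]{PP24}, and $h^2$ is unchanged by blowups and by adding $(-1)$-curves to the boundary \cite[Lemmas 2.11, 2.14(c)]{PP24}. On the other hand $h^2=0$ if $F\cdot D\le3$ and $F$ is transversal to $D$ \cite[Lemma 2.14(g)]{PP24}. So $D_{\rm hor}$ is a single inseparable $3$-section $H$.

Since $\operatorname{Pic}X$ is unimodular, \eqref{quad} then implies that the discriminant of $D-H$ is a square. Among the $23$ types this happens five times: in row 13 for $(i,k)=(6,1),(8,1),(1,2)$, and in row 14 for $(i,k)=(1,1),(4,1)$. The corresponding values of $\cf(H)$ are $\frac3{19},\frac8{11},\frac27,\frac17,\frac7{13}$, and \eqref{quad} fails for each of them.

Finally consider row 19, and suppose $F\cdot D\le5$. Put $s=F\cdot(T+E_1)$, $u=F\cdot E_2$, $z=F\cdot C$ and $\alpha=F\cdot A$. Pulling back $T\sim C\sim-K_Y$ gives $s+u+z=4-\alpha$ and $F\cdot A'=s+u+2\alpha-2$. So $F\cdot R\le\alpha+1$, and \eqref{quad} with $K_{\bar X}^2=\frac1{15}$ yields
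\[(6+6\alpha+s+3u)^2-5s^2-3(2z^2+2zu+3u^2)\le10(\alpha+1)^2 .\]
For $\alpha\ge1$ the left side is at least $36(\alpha+1)^2-81$. For $\alpha=0$ it equals $10(s(6-s)+6u-6)$, which is at least $20$ because $2\le s+u\le4$. Both are contradictions.

By \cite[Theorem E(b),(c)]{PP24}, a log terminal surface of height at least $3$ with a descendant with elliptic boundary has at least six exceptional curves over its canonical points. This leaves only rows 18 and 19, and $2[3]+[3,2]$ is not among the types listed in part (c) of that theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Assume (1), and apply Lemma \ref{cases}. Case (I) is settled by Proposition \ref{p41}. Cases (II) and (III) are settled by Propositions \ref{p42} and \ref{p5} if $D$ contains a $2$-section, and by Propositions \ref{p61} and \ref{p62} otherwise. This proves (2). The converse and the heights are given by Proposition \ref{p7}. Existence and the numbers of isomorphism classes were established in Section \ref{s3}.
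\end{proof}

\section{Comparison with other classification results}\label{s8}

For $\cha\ne2,3$, Lacini \cite{Lac} extended the method of Keel and McKernan \cite{KM} and placed all log terminal del Pezzo surfaces of rank one in $24$ overlapping series. See also Nagaoka's review \cite{Nag25} and the comparison with height $3$ in \cite{PP25}. In those characteristics our surfaces are therefore members of known series. In particular, the types in rows 21--23 were found by Nagaoka, who also proved their uniqueness \cite[Theorem 1.2]{Nag21}. There, Theorem \ref{thm} determines exactly which surfaces have height $4$ and counts them, by an argument independent of these works. We know of no earlier classification in height at least $4$ for $\cha=2,3$.

Scaling the boundary along a minimal model program is the idea behind the hunt of \cite{KM}. Our variation is to extract all heavy curves at once, so that every intermediate surface is canonical. The use of weights follows the classical Noether--Fano method. The count \eqref{excess} and the criterion \eqref{cf} are used as in \cite{PP24,PP25}.

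\begin{remark}
In row 12 the surface $Z$ has type $2\rD_4$, and it contains a cuspidal anticanonical curve disjoint from its $(-2)$-curves. So in characteristic $2$ this type occurs as a descendant with elliptic boundary, although \cite[Table 15]{PP24} does not record it. Our proof does not use that entry.
\end{remark}

\end{document}
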